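\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3.2cm,right=3.2cm,top=3.6cm,bottom=3.6cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sub}{\operatorname{Sub}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thm-intro}{Theorem}
\newtheorem{prop-intro}{Proposition}
\newtheorem{cor-intro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[URSs of irreducible lattices in products]{On uniformly recurrent subgroups of irreducible lattices in products}
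\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a product of at least two non-compact, compactly generated, topologically simple locally compact groups. We prove that every confined subgroup of $\Gamma$ has finite index. Hence every uniformly recurrent subgroup (URS) of $\Gamma$ is finite, every minimal action of $\Gamma$ on an infinite compact space is topologically free, and $\Gamma$ is either amenable or $C^\ast$-simple. This strengthens the Bader--Shalom normal subgroup theorem for simple factors, and extends to arbitrary such factors a theorem of Bader--Gelander--Levit on products of simple Lie groups. The lattice need not be cocompact. The main step is to show that a confined subgroup of $\Gamma$ is dense in every factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group, and let $\sub(\Gamma)$ be the compact space of its subgroups, on which $\Gamma$ acts by conjugation. A subgroup $H$ is \textbf{confined} if some finite subset of $\Gamma\setminus\{1\}$ meets all the conjugates of $H$. Equivalently, the trivial subgroup is not a limit of conjugates of $H$. A \textbf{URS} (uniformly recurrent subgroup) is a non-empty minimal closed invariant subset of $\sub(\Gamma)$ \cite{GW}. Non-trivial normal subgroups are confined, and so are the members of any URS other than $\{\{1\}\}$. In general the normal subgroups of a group say little about its URSs. For instance there are finitely generated simple groups with an infinite URS made of amenable subgroups \cite{LB17}.

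Margulis proved that the non-trivial normal subgroups of an irreducible lattice in a center-free semisimple Lie group of higher rank have finite index \cite{Margulis}. After the work of Burger--Mozes on products of trees \cite{BM2}, Bader--Shalom obtained the same conclusion for irreducible cocompact (or suitably integrable) lattices in products of compactly generated topologically simple groups \cite{BS}. In their study of URSs of hereditarily just-infinite groups, Francoeur and Le Boudec point out that the URSs of these lattices are not understood \cite[\S 4.3]{FLB}. The purpose of this article is to determine them.

We call a locally compact group $G$ \textbf{almost simple} if it is compactly generated and has a closed cocompact normal subgroup $M$ that is non-compact, topologically simple, and has trivial centralizer in $G$. The subgroup $M$ is the \textbf{monolith} of $G$. Every non-compact, compactly generated, topologically simple group is almost simple. So are the isotropic adjoint simple algebraic groups over local fields of any characteristic, and the non-compact closed groups of automorphisms of a thick locally finite tree that are $2$-transitive on the boundary \cite{BM1}.

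A lattice $\Gamma$ in $G_1\times\dots\times G_n$ is \textbf{irreducible} if each projection $p_i:\Gamma\to G_i$ is injective and has dense image. For non-discrete almost simple factors, this follows from the usual requirement that $\Gamma$ projects densely to all proper subproducts (Lemma \ref{lem-irr}). So for two such factors it just means that both projections are dense.

\begin{thm-intro}\label{thm-main}
Let $n\geq 2$, let $G_1,\dots,G_n$ be almost simple locally compact groups, and let $\Gamma$ be an irreducible lattice in $G_1\times\dots\times G_n$. Then every confined subgroup of $\Gamma$ has finite index in $\Gamma$.
\end{thm-intro}

The lattice is not assumed to be cocompact, finitely generated or integrable. The factors are not assumed to have property (T), to be linear, or to act on any particular space. The proof does not use the normal subgroup theorem, which it recovers for these lattices.

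\begin{cor-intro}\label{cor-urs}
Let $\Gamma$ be as in Theorem \ref{thm-main}. Then the following hold:
\begin{enumerate}
\item Every non-trivial URS of $\Gamma$ is the conjugacy class of a finite index subgroup.
\item Every minimal action of $\Gamma$ on an infinite compact space is topologically free.
\item For every subgroup $H$ of infinite index, the representation of $\Gamma$ on $\ell^2(\Gamma/H)$ weakly contains the regular representation.
\end{enumerate}
\end{cor-intro}

Following \cite{FLB}, let $\F$ be the class of groups whose largest amenable URS is a singleton.

\begin{cor-intro}\label{cor-Csimple}
Let $\Gamma$ be as in Theorem \ref{thm-main}. Then $\Gamma$ belongs to $\F$, and $\Gamma$ is $C^\ast$-simple if and only if one of the factors $G_i$ is non-amenable.
\end{cor-intro}

It is asked in \cite{FLB} whether there is a residually finite group with trivial amenable radical outside $\F$. We do not settle that question. Corollary \ref{cor-Csimple} only shows that no such group is found among these lattices.

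For lattices in higher rank semisimple Lie groups, the finiteness of URSs was proved under property (T) assumptions by Boutonnet--Houdayer \cite{BH}, Bader--Boutonnet--Houdayer--Peterson \cite{BBHP} and Fr\k{a}czyk--Gelander \cite{FG}. Bader--Gelander--Levit removed these assumptions, and also treated $S$-arithmetic groups in characteristic zero \cite{BGL}. For irreducible cocompact lattices in products of boundary-$2$-transitive groups of tree automorphisms, it is shown in \cite{BBHP} that non-trivial URSs consist of co-amenable subgroups. That case of Theorem \ref{thm-main} can also be approached by combining \cite{BBHP} with \cite{BGL}. Restrictions on lattice embeddings into products, for groups whose largest amenable URS comes from an extremely proximal action, were found by Le Boudec \cite{LB21}. The measurable counterpart of our problem is the Stuck--Zimmer conjecture, for which we refer to the recent work of Machado--Yifrach \cite{MY}.

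The known arguments for URSs rely on the structure of the factors, through parabolic subgroups, the Mautner phenomenon or the geometry of trees. Nothing of this kind is available for a general simple group. Moreover the factors may themselves have infinite URSs, as do the groups of tree automorphisms containing non-trivial elements that fix a half-tree. One has to prove that these URSs leave no trace on the lattice. This is the content of the following proposition.

\begin{prop-intro}\label{prop-free}
Let $\Gamma$ be as in Theorem \ref{thm-main}, and let $X$ be a minimal compact metrizable $G_i$-space. Then either the monolith of $G_i$ acts trivially on $X$, or $\Gamma$ acts topologically freely on $X$.
\end{prop-intro}

In \cite[\S 4.3]{FLB}, topological freeness of profinite actions is used to show that the members of a URS have large profinite closure. We follow the same scheme, with the factor $G_i$ in place of the profinite completion, and obtain:

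\begin{prop-intro}\label{prop-dense}
Let $\Gamma$ be as in Theorem \ref{thm-main}, and let $H$ be a confined subgroup of $\Gamma$. Then for every $i$, the closure of $p_i(H)$ contains the monolith of $G_i$.
\end{prop-intro}

To pass from large closures to finite index we use the following criterion, in which the factors need not be simple. Here $\Hom$ denotes continuous homomorphisms.

\begin{thm-intro}\label{thm-crit}
Let $n\geq 2$. For $1\leq i\leq n$, let $G_i$ be a compactly generated locally compact group and $M_i$ a closed cocompact normal subgroup of $G_i$. Assume $\Hom(M_i,\R)=0$ for $i\geq 2$. Let $\Gamma$ be a lattice in $G_1\times\dots\times G_n$ and $H$ a subgroup of $\Gamma$. Suppose that $M_i\leq\overline{p_i(H')}$ for every $i$ and every $H'$ in the closure of the conjugacy class of $H$ in $\sub(\Gamma)$. Then $H$ has finite index in $\Gamma$.
\end{thm-intro}

As in the proof of Margulis, there is an amenability half and a spectral half. The first adapts the use of stationary measures in \cite{BS}. The second belongs to the circle of ideas of \cite{Shalom,BGL,MY}. For cocompact lattices it is close to the spectral gap theorem of \cite{BGL}, which requires a dense projection for all limits of conjugates in the ambient group. Our hypothesis says nothing about conjugates that escape to infinity in the space of cosets of $\Gamma$. While \cite{BGL} differentiates an almost invariant vector, we integrate it by solving a Poisson equation, and then only examine the solution near typical points of a F\o lner set.

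Theorem \ref{thm-crit} is used twice: at the very end, and also within the proof of Proposition \ref{prop-free}. There it is applied to a normal subgroup of an auxiliary lattice, whose first factor is no longer simple. That step is inspired by the work of Creutz--Shalom on commensurators \cite{CS}.

\section{Preliminaries}

Locally compact groups are second countable. Their actions, representations and homomorphisms are continuous. If a group $\Gamma$ acts on a space $X$, then $\Gamma_x^0$ is the subgroup of elements that are the identity near the point $x$. The action is \textbf{topologically free} if all the $\Gamma_x^0$ are trivial. In a product $G_1\times\dots\times G_n$ we view each $G_i$ as a subgroup, and we write $g_i=p_i(g)$.

\subsection{The space of subgroups and URSs}

For $G$ locally compact, $\sub(G)$ is the set of closed subgroups of $G$ with the Chabauty topology. It is a compact metrizable $G$-space. If $L_k\to L$, then every element of $L$ is the limit of a sequence of elements of the $L_k$. For $g\in G$, the set $\{L: g\in L\}$ is closed. The sets $\{L: L\cap O\neq\emptyset\}$, for $O$ open in $G$, generate the Borel $\sigma$-algebra.

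\begin{lem}\label{lem-stab}
Suppose a countable group $\Gamma$ acts minimally on a compact space $X$, and the action is not topologically free. Then $\Gamma_x^0$ is confined for every $x\in X$.
\end{lem}

\begin{proof}
Some $a\neq 1$ is the identity on a non-empty open set $V$. Finitely many translates $\gamma V$ cover $X$, and the corresponding elements $\gamma a\gamma^{-1}$ form a finite set that meets $\Gamma_y^0$ for every $y$. All conjugates of $\Gamma_x^0$ are of this form.
\end{proof}

\subsection{Cocompact subgroups}

The first statement below rests on the well-known openness of cocompactness, see for instance \cite{GL}.

\begin{lem}\label{lem-cocompact}
Let $G$ be a compactly generated locally compact group.
\begin{enumerate}
\item\label{item-conj} If a cocompact subgroup $L'\in\sub(G)$ is a limit of conjugates of $L\in\sub(G)$, then $L'$ is a conjugate of $L$.
\item\label{item-finite} Let $A$ be a countable subgroup of $G$ whose closure contains a closed cocompact subgroup $M$ with $\Hom(M,\R)=0$. Then there is a finite set $S\subseteq A$ such that every closed subgroup $L$ containing $S$ is cocompact and satisfies $\Hom(L,\R)=0$.
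\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be any subgroup with cocompact closure. Choose a relatively compact, open, symmetric, generating identity neighbourhood $U$ with $G=\overline{A}U$. As $U$ is open, $G=AU$. So there is a finite set $T\subseteq A$ such that
\begin{equation}\label{eq-TU}
\overline{U}^{\,2}\subseteq TU.
\end{equation}
By induction (\ref{eq-TU}) gives $U^m\subseteq\langle T\rangle U$ for all $m$, so $G=\langle T\rangle U$.

(\ref{item-conj}) Take $A=L'$. By compactness, (\ref{eq-TU}) persists when the elements of $T$ are slightly moved. So every subgroup close to $L'$ is cocompact, and hence $L$ is cocompact. The conjugacy class of $L$ is then compact, so it contains $L'$.

(\ref{item-finite}) Let $L$ be a closed subgroup containing $T$. Then $L$ is cocompact and $L=\langle T\rangle(L\cap U)$. Let $\chi\in\Hom(L,\R)$ and $b=\sup_{L\cap U}|\chi|<\infty$. For $u\in L\cap U$ we have $u^2\in T(L\cap U)$, so $2b\leq\max_T|\chi|+b$. Therefore
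\begin{equation}\label{eq-chi}
\sup_{L\cap U}|\chi|\leq\max_T|\chi|,
\end{equation}
and $\chi$ is determined by its restriction to $T$.

Write $A$ as an increasing union of finitely generated subgroups $A_k$ containing $T$, and let $W_k\subseteq\R^T$ be the image of $\Hom(\overline{A_k},\R)$. These subspaces decrease. An element of their intersection defines a homomorphism $A\to\R$, which is bounded on $A\cap U$ by (\ref{eq-chi}). It is therefore continuous, and extends to $\overline{A}$. The extension vanishes on the cocompact subgroup $M$, so it is bounded, hence zero. Thus $W_k=0$ for some $k$, and we take for $S$ a finite generating set of $A_k$.
\end{proof}

\subsection{Almost simple groups}

\begin{lem}\label{lem-simple}
Let $G$ be almost simple, with monolith $M$.
\begin{enumerate}
\item\label{item-normalized} Every non-trivial closed subgroup of $G$ normalized by $M$ contains $M$.
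\item\label{item-dichotomy} Either $G$ is totally disconnected, or $G$ is a Lie group with identity component $M$.
\item\label{item-reps} We have $\Hom(M,\R)=0$, and every finite dimensional unitary representation of $M$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{item-normalized}) If $L$ is such a subgroup, then $L\cap M$ is a closed normal subgroup of $M$ containing $[L,M]\neq\{1\}$.

(\ref{item-dichotomy}) The group $M$ is either totally disconnected or connected. In the first case the identity component of $G$ centralizes $M$, so it is trivial. In the second case $M$ is a center-free simple Lie group by the Gleason--Yamabe theorem. Its outer automorphism group is finite, so $M$ has finite index in $G$.

(\ref{item-reps}) The first claim holds because $M$ is topologically simple and non-abelian. A non-trivial finite dimensional unitary representation of $M$ would be faithful. This is impossible for a non-compact simple Lie group. If $M$ is totally disconnected, it forces the compact open subgroups of $M$ to be finite. Being cocompact in $G$, the group $M$ is compactly generated. So it would be an infinite, finitely generated, simple linear group, contradicting Malcev's theorem.
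\end{proof}

\begin{lem}\label{lem-irr}
Let $\Gamma$ be a lattice in a product of almost simple groups $G_1,\dots,G_n$, with $n\geq2$. If $\Gamma$ is irreducible, then all the $G_i$ are non-discrete. Conversely, if the $G_i$ are non-discrete and $\Gamma$ projects densely to every proper subproduct, then $\Gamma$ is irreducible.
\end{lem}

\begin{proof}
Let $N=\Gamma\cap\ker p_i$. If $G_i$ is discrete, then $N$ is a lattice in the non-compact open subgroup $\ker p_i$, so $N$ is non-trivial. Under the assumptions of the converse, $N$ is a discrete normal subgroup of $\ker p_i$. If $p_j(N)\neq\{1\}$ for some $j$, then $N$ meets the monolith $M_j$ non-trivially, and so contains it. Then $M_j$ is discrete and finitely generated, so its centralizer in $G_j$ is open. This makes $G_j$ discrete, a contradiction.
\end{proof}

\subsection{Averaging operators}

Let $G$ be unimodular and compactly generated. A probability measure $\mu$ on $G$ is \textbf{admissible} if it is symmetric and has a continuous compactly supported density that is positive on a generating identity neighbourhood. On any given compact set, the density of $\mu^{\ast k}$ is then bounded away from zero for $k$ large enough. A product of admissible measures is admissible on the product group.

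\begin{lem}\label{lem-gradient}
Let $\mu$ be admissible, and let $\pi$ be an orthogonal or unitary representation of $G$. Set $\Delta=1-\pi(\mu)$ and $\nabla_g=\pi(g)-1$. Then
\[ 2\langle\Delta v,w\rangle=\int\langle\nabla_gv,\nabla_gw\rangle\,d\mu(g). \]
For every compact set $B\subseteq G$ there is a constant $c$, independent of $\pi$, such that $\|\nabla_gv\|^2\leq c\,\langle\Delta v,v\rangle$ for all $g\in B$ and all $v$.
\end{lem}

\begin{proof}
The identity follows by expanding, as $\pi(\mu)$ is self-adjoint. Let $V$ be a compact identity neighbourhood, and choose $k$ such that the density of $\mu^{\ast k}$ is bounded away from zero on $BV\cup V$. Average the inequality $\|\nabla_gv\|^2\leq2\|\nabla_{gh}v\|^2+2\|\nabla_hv\|^2$ over $h\in V$. This bounds $\|\nabla_gv\|^2$ by a constant times $\langle(1-\pi(\mu)^k)v,v\rangle$, which is at most $k\langle\Delta v,v\rangle$.
\end{proof}

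\section{A criterion for finite index}\label{sec-crit}

Throughout this section $G_i$, $M_i$, $\Gamma$ and $H$ are as in Theorem \ref{thm-crit}, and $G=G_1\times\dots\times G_n$. Since $G$ contains a lattice, the groups $G_i$ are unimodular. We fix an admissible measure $\mu_i$ on each $G_i$. We denote by $\X$ the closure of the conjugacy class of $H$ in $\sub(\Gamma)$.

\begin{defi}
A subgroup $D$ of $G$ is \textbf{large} if $M_i\leq\overline{p_i(D)}$ for every $i$.
\end{defi}

By assumption the members of $\X$ are large. Since the $M_i$ are normal, so are all their conjugates in $G$.

\subsection{Co-amenability}

\begin{prop}\label{prop-coamenable}
There is a $\Gamma$-invariant mean on $\ell^\infty(\Gamma/H)$.
\end{prop}

\begin{proof}
By weak-$\ast$ compactness, it suffices to find an invariant state on each separable, unital, invariant $C^\ast$-subalgebra of $\ell^\infty(\Gamma/H)$. The spectrum $Z$ of such an algebra is a compact metrizable $\Gamma$-space in which some point fixed by $H$ has a dense orbit. It follows that every point of $Z$ is fixed by some member of $\X$.

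Let $\widetilde Z=(G\times Z)/\Gamma$ be the induced $G$-space. All its point stabilizers are large. It maps properly onto $G/\Gamma$, so the probability measures on $\widetilde Z$ that project to the invariant probability measure of $G/\Gamma$ form a non-empty compact convex $G$-invariant set. The convolutions by the $\mu_i$ commute, so by the Markov--Kakutani theorem this set contains a measure $\nu$ with $\mu_i\ast\nu=\nu$ for all $i$.

Fix $i$. We claim that $\nu$ is $M_i$-invariant. Let $G'$ be the product of the other factors, and $\mu'$ the product of the measures $\mu_j$, $j\neq i$. For a real function $f\in C_c(\widetilde Z)$, set
\[ P'f(z)=\int f(uz)\,d\mu'(u),\qquad f_t=\frac1t\sum_{k=1}^t(P')^kf,\qquad \bar f=\limsup_{t\to\infty}f_t. \]
For $g\in G_i$ we have $(f\circ g)_t=f_t\circ g$, so $\|f_t\circ g-f_t\|_\infty\leq\|f\circ g-f\|_\infty$. For $u\in G'$ we have $\|f_t\circ u-f_t\|_\infty\leq\|f\|_\infty\|\mu'\ast\delta_u-\mu'\|$. Both bounds tend to zero at the identity and do not depend on $t$. So the Borel function $\bar f$ is continuous along every $G$-orbit.

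Since $\mu'\ast\nu=\nu$, Hopf's ergodic theorem says that $f_t\to\bar f$ almost everywhere. Hence $P'\bar f=\bar f$ almost everywhere and $\int\bar f\,d\nu=\int f\,d\nu$. Expanding the square, we get for every $k$
\[ \iint|\bar f(uz)-\bar f(z)|^2\,d\mu'^{\ast k}(u)\,d\nu(z)=0. \]
By continuity along orbits, for almost every $z$ the function $\bar f$ is constant on $G'z$. Fix such a $z$. If $h=(h_i,h')\in G_i\times G'$ fixes $z$, then $\bar f(h_iz)=\bar f(h'^{-1}z)=\bar f(z)$. The stabilizer of $z$ is large, so by continuity $\bar f(gz)=\bar f(z)$ for all $g\in M_i$. Applying the ergodic theorem to $f\circ g$ as well, we obtain for $g\in M_i$
\[ \int f\circ g\,d\nu=\int\bar f\circ g\,d\nu=\int\bar f\,d\nu=\int f\,d\nu. \]
This proves the claim.

Averaging $\nu$ over the compact group $G/(M_1\times\dots\times M_n)$ gives a $G$-invariant probability measure on $\widetilde Z$. Its lift to $G\times Z$ is the product of a Haar measure with a finite measure on $Z$. The latter is $\Gamma$-invariant because $G$ is unimodular.
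\end{proof}

\subsection{A local estimate}

In the rest of the section functions are real valued. For a function $\Phi$ on $G$, or on a space of cosets $H\backslash G$, we write
\[ R_g\Phi(x)=\Phi(xg),\qquad\nabla_g=R_g-1,\qquad P_i=\int R_s\,d\mu_i(s),\qquad\Delta_i=1-P_i. \]
We also set $P=P_1\cdots P_n$ and $\Delta=\Delta_1+\dots+\Delta_n$. Operators attached to different factors commute. The operator $P$ is given by a continuous compactly supported density $\kappa$ on $G$, the product of the densities of the $\mu_i$. We refer to $\nabla_s\nabla_t\Phi$, for $s\in G_i$, $t\in G_j$ and $i\neq j$, as a \textbf{mixed difference} of $\Phi$.

\begin{lem}\label{lem-liouville}
Let $F$ be a continuous function on $G$ that is left invariant under a large subgroup $D$. Suppose that all mixed differences of $F$ vanish, and that each $\Delta_iF$ is constant. Then $F$ is constant.
\end{lem}

\begin{proof}
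We may assume $F(1)=0$. The vanishing of mixed differences gives $F(g)=\sum_iF_i(g_i)$, where $F_i$ is the restriction of $F$ to $G_i$. For $h\in D$ and $g\in G$ we have
\[ \sum_i\big(F_i(h_ig_i)-F_i(g_i)\big)=0, \]
so the $i$-th term does not depend on $g_i$. Let $L_i=\overline{p_i(D)}$. By continuity there is $\chi_i\in\Hom(L_i,\R)$ with $F_i(lx)=\chi_i(l)+F_i(x)$ for all $l\in L_i$ and $x\in G_i$. Moreover $\sum_i\chi_i(h_i)=0$ for $h\in D$. For $i\geq2$, the homomorphism $\chi_i$ vanishes on the cocompact subgroup $M_i$, so it is zero. It follows that $\chi_1$ vanishes on $p_1(D)$, so $\chi_1=0$ too.

Each $F_i$ is thus invariant under a cocompact subgroup, and attains its maximum and its minimum. Evaluating the constant $\Delta_iF_i$ at these two points shows that it is zero. The set where $F_i$ is maximal is then stable under right multiplication by $\supp\mu_i$, so it equals $G_i$.
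\end{proof}

\begin{lem}\label{lem-ascoli}
Let $(\Phi_k)$ be a sequence of continuous functions on $G$ that is uniformly bounded on compact sets. Suppose that $(\Delta_i\Phi_k)$ converges uniformly on compact sets for every $i$. Then a subsequence of $(\Phi_k)$ converges uniformly on compact sets.
\end{lem}

\begin{proof}
We have $\Phi_k=P\Phi_k+\sum_iP_1\cdots P_{i-1}\Delta_i\Phi_k$. The sum converges by assumption, and the Arzel\`a--Ascoli theorem applies to $(P\Phi_k)$.
\end{proof}

For each $i$, choose a relatively compact, open, symmetric, generating identity neighbourhood $U_i$ of $G_i$ with $G_i=M_iU_i$. Let $B_m=\prod_i\overline{U_i}^{\,m}$. Every compact subset of $G$ lies in some $B_m$. For a continuous function $\Phi$ on $G$, let $q_m(\Phi)$ be the supremum of all the numbers
\[ |\Delta_i\Phi(g)|\qquad\text{and}\qquad|\nabla_s\nabla_t\Phi(g)|, \]
where $i\neq j$, $g\in B_m$, $s\in B_m\cap G_i$ and $t\in B_m\cap G_j$. Changing the coordinates of $g$ one at a time, we see that
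\begin{equation}\label{eq-coordinate}
|\nabla_s\Phi(g)-\nabla_s\Phi(g_i)|\leq n\,q_m(\Phi)\qquad(g\in B_m,\ s\in B_m\cap G_i).
\end{equation}
The next proposition says that for functions invariant under a large subgroup, these second order quantities control the function itself.

\begin{prop}\label{prop-local}
Let $C\subseteq G$ be compact and $m\geq2$. There exist $m'$ and $c$ such that
\[ \sup_{B_m}|\Phi|\leq c\,q_{m'}(\Phi) \]
for every continuous function $\Phi$ on $G$ with $\Phi(1)=0$ that is left invariant under $x^{-1}H'x$ for some $x\in C$ and $H'\in\X$.
\end{prop}

\begin{proof}
Otherwise there are such functions $\Phi_k$, invariant under $D_k=x_k^{-1}H_kx_k$, with $\sup_{B_m}|\Phi_k|=1$ and $q_k(\Phi_k)\to0$. We may assume that $x_k\to x$ in $C$ and $H_k\to H'$ in $\X$. The subgroup $D=x^{-1}H'x$ is large, and each $h\in D$ is the limit of a sequence $h^{(k)}\in D_k$.

We first show that $(\Phi_k)$ is uniformly bounded on compact sets. Fix $i$ and $g\in G$. Since $G_i=M_iU_i=p_i(D)U_i$, there is $h\in D$ with $h_ig_i\in U_i$. For $g'$ in a small compact neighbourhood of $g$ and $k$ large, we have $h^{(k)}g'\in B_k$ and $p_i(h^{(k)}g')\in U_i$. For $s\in U_i$, left invariance and (\ref{eq-coordinate}) give
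\[ |\nabla_s\Phi_k(g')|=|\nabla_s\Phi_k(h^{(k)}g')|\leq|\nabla_s\Phi_k(p_i(h^{(k)}g'))|+n\,q_k(\Phi_k)\leq 2+n\,q_k(\Phi_k), \]
where the last step uses $U_i^2\subseteq B_m$. So on any compact set, and for $k$ large, the increments of $\Phi_k$ along elements of $U_1\cup\dots\cup U_n$ are at most $3$ in absolute value. Since $\Phi_k(1)=0$, this gives the desired bound.

By Lemma \ref{lem-ascoli}, a subsequence converges uniformly on compact sets to a function $F$. It is left invariant under $D$, its mixed differences vanish, and $\Delta_iF=0$ for all $i$. By Lemma \ref{lem-liouville} it is constant. This contradicts $F(1)=0$ and $\sup_{B_m}|F|=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-crit}}

Assume for a contradiction that $H$ has infinite index. Then $Y=H\backslash G$ has infinite invariant measure. Below, $\|\cdot\|$ is the norm of $L^2(Y)$. We will construct a function that violates Lemma \ref{lem-liouville}.

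\medskip
\noindent\emph{Step 1: F\o lner sets.} By Proposition \ref{prop-coamenable} there are non-empty finite sets $E_k\subseteq H\backslash\Gamma$ with $|E_k\gamma\mathbin{\triangle}E_k|/|E_k|\to0$ for all $\gamma\in\Gamma$. Let $\Omega$ be a Borel fundamental domain for the left action of $\Gamma$ on $G$, and let
\[ A_k=\{H\gamma x: H\gamma\in E_k,\ x\in\Omega\}\subseteq Y,\qquad a_k=\|\one_{A_k}\|. \]
We usually drop the index $k$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$. For $x\in\Omega$ and $g\in G$, define $c(x,g)\in\Gamma$ by $xg\in c(x,g)\Omega$. Then
\[ \|\nabla_g\one_A\|^2=\int_\Omega|E\,c(x,g)\mathbin{\triangle}E|\,dx=o(a^2) \]
by dominated convergence. Dominated convergence and Lemma \ref{lem-gradient} then give $\langle\Delta\one_A,\one_A\rangle=o(a^2)$. By the same lemma, $\|\nabla_g\one_A\|=o(a)$ uniformly for $g$ in compact sets.

\medskip
\noindent\emph{Step 2: the Poisson equation.} The $\Delta_i$ are commuting non-negative operators on $L^2(Y)$. The kernel of $\Delta$ consists of invariant vectors, so it is zero. Hence we can choose $\varepsilon=\varepsilon_k>0$ so small that $\psi=(\Delta+\varepsilon)^{-1}\one_A$ satisfies $\|\Delta\psi-\one_A\|\leq a/k$. The joint functional calculus gives
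\[ \|\Delta_i\psi\|\leq a,\qquad\langle\Delta\Delta_i\psi,\Delta_i\psi\rangle\leq\langle\Delta\one_A,\one_A\rangle,\qquad\langle\Delta_i\Delta_j\psi,\psi\rangle\leq a^2. \]
For $s\in G_i$ and $t\in G_j$ in fixed compact sets, with $i\neq j$, two applications of Lemma \ref{lem-gradient} give
\[ \|\nabla_s\nabla_t\psi\|^2\leq c\,\|\Delta_i^{1/2}\nabla_t\psi\|^2=c\,\|\nabla_t\Delta_i^{1/2}\psi\|^2\leq c^2\langle\Delta_i\Delta_j\psi,\psi\rangle. \]
Altogether, uniformly for $g\in G$, $s\in G_i$ and $t\in G_j$ in compact sets,
\begin{equation}\label{eq-L2}
\begin{aligned}
\|\Delta_i\psi\|&=O(a), &\qquad \|\nabla_s\nabla_t\psi\|&=O(a),\\
\|\nabla_g\Delta_i\psi\|&=o(a), & \|\Delta\psi-\one_A\|&=o(a).
\end{aligned}
\end{equation}
Let $\phi=P\psi$, which is a continuous function on $Y$. The contraction $P$ commutes with the $\Delta_i$, and $\|P\one_A-\one_A\|=o(a)$. So the same argument shows that (\ref{eq-L2}) also holds for $\phi$.

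\medskip
\noindent\emph{Step 3: pointwise bounds.} For $y\in Y$ define a function on $G$ by
\[ \Phi_y(g)=\phi(yg)-\phi(y). \]
If $y=H\gamma x$, then $\Phi_y$ is left invariant under $x^{-1}(\gamma^{-1}H\gamma)x$. Set also
\[ \omega_m(y)=\max_i\sup_{g\in B_m}|\Delta_i\Phi_y(g)-\Delta_i\Phi_y(1)|. \]
Fix $m$. Recall that $P\theta(yg)=\int\theta(yz)\kappa(g^{-1}z)\,dz$ for $\theta\in L^2(Y)$. We claim that there are $c$ and $B=B_{m''}$, independent of $k$, such that for almost every $y$ and all $g\in B_m$, $s\in B_m\cap G_i$, $t\in B_m\cap G_j$ with $i\neq j$,
\begin{align*}
|\Delta_i\phi(yg)|&\leq c\int_B|\Delta_i\psi(yz)|\,dz,\\
|\Delta_i\phi(yg)-\Delta_i\phi(y)|&\leq c\int_B|\nabla_z\Delta_i\psi(y)|\,dz,\\
|\nabla_s\nabla_t\phi(yg)|&\leq c\int_B|\nabla_{z_i}\nabla_{z_j}\psi(yz')|\,dz.
\end{align*}
Here $z'$ is obtained from $z$ by replacing its $i$-th and $j$-th coordinates by $1$. The first inequality is immediate. The second holds because $z\mapsto\kappa(g^{-1}z)-\kappa(z)$ has integral zero. For the third, $\nabla_s\nabla_t\phi(yg)$ is the integral of $\psi(yz)$ against a bounded kernel of the form $\prod_l\xi_l(z_l)$, in which $\xi_i$ and $\xi_j$ have integral zero. So one may add to $\psi(yz)$ terms that do not depend on $z_i$ or do not depend on $z_j$, and thereby replace it by $\nabla_{z_i}\nabla_{z_j}\psi(yz')$.

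By Minkowski's inequality and (\ref{eq-L2}), the function $y\mapsto q_m(\Phi_y)$ has norm $O(a)$, and $\omega_m$ has norm $o(a)$.

From now on $y$ is a uniformly distributed random point of $A_k$. We say that a sequence of random variables is \emph{tight} if for every $\delta>0$ there is a constant that bounds each of them in absolute value with probability at least $1-\delta$. By Chebyshev's inequality, for every $m$,
\begin{equation}\label{eq-proba}
q_m(\Phi_y)\text{ is tight},\qquad\omega_m(y)\to0\ \text{ and }\ \Delta\Phi_y(1)\to1\ \text{ in probability}.
\end{equation}
When we write $y=H\gamma x$ with $x\in\Omega$, the point $x$ is uniformly distributed in $\Omega$ for every $k$. So it lies in a fixed compact set with probability as close to $1$ as we wish. Proposition \ref{prop-local} therefore implies that for every $m$,
\begin{equation}\label{eq-tight}
\sup_{B_m}|\Phi_y|\text{ is tight}.
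\end{equation}

\medskip
\noindent\emph{Step 4: mixed differences tend to zero.} Fix $i\neq j$ and $t\in G_j$. Set
\[ u=\nabla_t\phi,\qquad w=\arctan u,\qquad v=\one_Aw. \]
We have $\|\Delta_iu\|=\|\nabla_t\Delta_i\phi\|=o(a)$ and $\|v\|\leq2a$. By Lemma \ref{lem-gradient},
\[ \int\langle\nabla_su,\nabla_sv\rangle\,d\mu_i(s)=2\langle\Delta_iu,v\rangle=o(a^2). \]
Now $\nabla_sv=\one_A\nabla_sw+(\nabla_s\one_A)R_sw$. Uniformly for $s\in\supp\mu_i$, the last term has norm $o(a)$, while $\|\nabla_su\|=O(a)$. Therefore
\[ \frac1{a^2}\int\!\!\int_A\big(u(ys)-u(y)\big)\big(\arctan u(ys)-\arctan u(y)\big)\,dy\,d\mu_i(s)\longrightarrow0. \]
The integrand is non-negative. Where $|u(y)|$ and $|u(ys)|$ are at most $r$, it is at least $(u(ys)-u(y))^2/(1+r^2)$. Take $s$ random with law $\mu_i$, independent of $y$. The variables $u(y)=\Phi_y(t)$ and $u(ys)=\Phi_y(st)-\Phi_y(s)$ are tight by (\ref{eq-tight}). It follows that $\nabla_s\nabla_t\phi(y)\to0$ in probability. For fixed $g\in G$, the total variation distance between the laws of $y$ and $yg$ tends to zero by Step 1. So $\nabla_s\nabla_t\Phi_y(g)\to0$ in probability as well.

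Choose a probability measure $\rho$ on $G$ with full support, and define
\[ J(\Phi)=\sum_{i\neq j}\iiint\min\big(1,|\nabla_s\nabla_t\Phi(g)|\big)\,d\mu_i(s)\,d\mu_j(t)\,d\rho(g). \]
By dominated convergence, the expectation of $J(\Phi_y)$ tends to zero.

\medskip
\noindent\emph{Step 5: conclusion.} Choose a compact set $C\subseteq G$ that contains $x$ with probability at least $3/4$. By (\ref{eq-proba}) and (\ref{eq-tight}), there are constants $c_m$ such that for every $k$, with probability at least $3/4$,
\[ \sup_{B_m}|\Phi_y|+q_m(\Phi_y)\leq c_m\qquad\text{for all }m. \]
By (\ref{eq-proba}) and Step 4, there is a sequence $\delta_k\to0$ such that with probability at least $3/4$,
\[ J(\Phi_y)+|\Delta\Phi_y(1)-1|+\sum_m2^{-m}\min(1,\omega_m(y))\leq\delta_k. \]
For each $k$, pick a point $y_k=H\gamma_kx_k\in A_k$ in the intersection of these three events, and let $\Phi_k$ be the corresponding function.

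Along a subsequence, $x_k\to x_\infty$ and $\gamma_k^{-1}H\gamma_k\to H'\in\X$, and each $\Delta_i\Phi_k$ converges uniformly on compact sets to a constant $\lambda_i$. These constants satisfy $\sum_i\lambda_i=1$. By Lemma \ref{lem-ascoli}, a further subsequence of $(\Phi_k)$ converges uniformly on compact sets to a function $F$. This function is left invariant under the large subgroup $x_\infty^{-1}H'x_\infty$, and it satisfies $\Delta_iF=\lambda_i$ and $J(F)=0$.

By continuity, $J(F)=0$ means that $\nabla_s\nabla_tF=0$ for $s\in\supp\mu_i$ and $t\in\supp\mu_j$. For fixed $t$, the set of $s\in G_i$ with $\nabla_s\nabla_tF=0$ is a subgroup, and likewise with the roles exchanged. So all mixed differences of $F$ vanish. By Lemma \ref{lem-liouville}, $F$ is constant. Then every $\lambda_i$ is zero, which contradicts $\sum_i\lambda_i=1$. \qed

\section{On the closures of a confined subgroup}

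In this section $G_1,\dots,G_n$ are almost simple with monoliths $M_1,\dots,M_n$, where $n\geq2$, and $\Gamma$ is an irreducible lattice in $G=G_1\times\dots\times G_n$. By symmetry it is enough to prove Propositions \ref{prop-free} and \ref{prop-dense} for $i=1$.

\subsection{Equivariant families of subgroups}

The following lemma is a variant of a known fact: the product of an ergodic stationary action with a weakly mixing measure preserving action is ergodic. See for instance \cite{Bjorklund}.

\begin{lem}\label{lem-ergodic}
Let $X$ be a non-empty compact metrizable $G_1$-space. For each $j\geq2$, let $L_j:X\to\sub(G_j)$ be a Borel map such that $L_j(\gamma_1x)=\gamma_jL_j(x)\gamma_j^{-1}$ for all $\gamma\in\Gamma$ and $x\in X$. Then there is $x\in X$ such that $L_j(x)$ is normalized by $M_j$ for every $j\geq2$.
\end{lem}

\begin{proof}
Let $\mu$ be an admissible measure on $G_1$, and $\nu$ a probability measure on $X$ with $\mu\ast\nu=\nu$. Let $\pi$ be the representation of $G$ on $L^2(G/\Gamma)$. Fix $j\geq2$ and a continuous function $b$ on $\sub(G_j)$. For $x\in X$, the formula
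\[ v_x(g\Gamma)=b\big(g_j\,L_j(g_1^{-1}x)\,g_j^{-1}\big) \]
defines a bounded function on $G/\Gamma$, by the equivariance of $L_j$. The map $x\mapsto v_x\in L^2(G/\Gamma)$ is Borel, bounded and $G_1$-equivariant. Each $v_x$ is invariant under the factors $G_l$ with $l\neq1,j$.

The operator $T=\int\langle\,\cdot\,,v_x\rangle v_x\,d\nu(x)$ is positive and of trace class. Stationarity of $\nu$ gives $T=\int\pi(s)T\pi(s)^{-1}\,d\mu(s)$. Lemma \ref{lem-gradient}, applied in the space of Hilbert--Schmidt operators, shows that $T$ commutes with $\pi(G_1)$. The eigenspaces of $T$ for non-zero eigenvalues are finite dimensional, so $M_1$ acts trivially on them by Lemma \ref{lem-simple}. Almost every $v_x$ is orthogonal to $\ker T$, and is therefore $M_1$-invariant.

So almost every $v_x$ is invariant under the normal subgroup $N=M_1\times\prod_{l\neq1,j}G_l$ of $G$. The $N$-invariant vectors of $\pi$ form the subspace $L^2(G/\overline{N\Gamma})$. The set $G_1\overline{N\Gamma}$ is closed because $G_1/M_1$ is compact, and it is dense because $p_j(\Gamma)$ is dense. Hence the compact group $G_1/M_1$ acts transitively on $G/\overline{N\Gamma}$. By the Peter--Weyl theorem, its isotypic components in $L^2(G/\overline{N\Gamma})$ are finite dimensional. They are preserved by $G_j$, so $M_j$ acts trivially on them, again by Lemma \ref{lem-simple}. Thus $v_x$ is $M_j$-invariant for almost every $x$.

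For each $j$, choose a countable family of functions $b$ that separates the points of $\sub(G_j)$, and a countable dense subset of $M_j$. Fix $x$ for which the above holds for all $j$ and all these $b$. Then for almost every $g\in G$ and every $j$, the subgroup $g_jL_j(g_1^{-1}x)g_j^{-1}$ is normalized by the chosen dense subset of $M_j$, and hence by $M_j$. Since $M_j$ is normal in $G_j$, the point $g_1^{-1}x$ has the required property.
\end{proof}

\subsection{Actions that extend to a factor}

\begin{proof}[Proof of Proposition \ref{prop-free}]
Let $X$ be a minimal compact metrizable $G_1$-space on which $\Gamma$ does not act topologically freely. We must show that $M_1$ acts trivially. For $V\subseteq X$, let $\Fix(V)$ be the closed subgroup of $G_1$ that fixes $V$ pointwise. By Lemma \ref{lem-simple} there are two cases.

\medskip
\noindent\emph{Case 1: $G_1$ is a Lie group with identity component $M_1$.} There are a non-empty open set $V$ and a non-trivial element $a\in\Fix(V)$. Shrinking $V$, we may assume that $\dim\Fix(V')=\dim\Fix(V)$ for all non-empty open sets $V'\subseteq V$. All these groups then have the same identity component $W$. Choose a non-empty open set $V'$ and a connected open identity neighbourhood $O\subseteq M_1$ with $OV'\subseteq V$. For $g\in O$ we have $g\Fix(V')g^{-1}=\Fix(gV')$. So $W$ is normalized by $O$, and hence by $M_1$.

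The group $\Fix(V')$ contains the connected set $\{g^{-1}ag:g\in O\}$. This set is not a point, since $a$ does not centralize $M_1$. So $W$ is non-trivial, and it contains $M_1$ by Lemma \ref{lem-simple}. The set of points fixed by $M_1$ is thus non-empty. It is closed and $G_1$-invariant, so it equals $X$.

\medskip
\noindent\emph{Case 2: $G_1$ is totally disconnected.} Since $p_1(\Gamma)$ is dense, $\Gamma$ acts minimally on $X$. By Lemma \ref{lem-stab}, $\Gamma_x^0$ is non-trivial for every $x$. For $j\geq2$ set
\[ L_j(x)=\overline{p_j(\Gamma_x^0)}. \]
These subgroups are non-trivial because $p_j$ is injective on $\Gamma$. The maps $L_j$ are equivariant. They are Borel, since the set of $x$ such that $L_j(x)$ meets a given open subset of $G_j$ is open. By Lemmas \ref{lem-ergodic} and \ref{lem-simple}, there is $x\in X$ with $M_j\leq L_j(x)$ for all $j\geq2$. Lemma \ref{lem-cocompact} then provides a finite set $S\subseteq\Gamma_x^0$ with the following property:
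\begin{itemize}
\item[($\ast$)] for $j\geq2$, every closed subgroup $L$ of $G_j$ containing $p_j(S)$ is cocompact and satisfies $\Hom(L,\R)=0$.
\end{itemize}

The set $S$ acts trivially on a neighbourhood of $x$. By continuity of the action, this neighbourhood contains a non-empty open set $V$ that is invariant under some compact open subgroup $K$ of $G_1$. Define
\[ \Lambda=\Gamma\cap p_1^{-1}(K),\qquad N=\langle\lambda S\lambda^{-1}:\lambda\in\Lambda\rangle,\qquad\Gamma'=N\Lambda. \]
The subgroup $N$ is normal in $\Gamma'$ and acts trivially on $V$. For $1\leq j\leq n$ let
\[ G_j'=\overline{p_j(\Gamma')},\qquad M_j'=\overline{p_j(N)}, \]
so that $M_j'$ is a closed normal subgroup of $G_j'$. We check that Theorem \ref{thm-crit} applies to these groups.

For $j\geq2$, property ($\ast$) says that $M_j'$ and $G_j'$ are cocompact in $G_j$, and that $\Hom(M_j',\R)=0$. In particular $G_j'$ is compactly generated. For $j=1$, note that $p_1(\Lambda)$ is dense in $K$. So $G_1'$ is the open subgroup generated by $K$ and the finite set $p_1(S)$, and
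\[ G_1'=M_1'K=p_1(N)K. \]
Hence $G_1'$ is compactly generated and $M_1'$ is cocompact in $G_1'$. The equality $G_1'=p_1(N)K$ also shows that $\Gamma'=\Gamma\cap p_1^{-1}(G_1')$. Therefore $\Gamma'$ is a lattice in the open subgroup $p_1^{-1}(G_1')$ of $G$. It is then a lattice in the intermediate closed subgroup $G_1'\times\dots\times G_n'$ \cite[Lemma 1.6]{Raghunathan}. Finally, the conjugacy class of $N$ in $\Gamma'$ is $\{N\}$.

By Theorem \ref{thm-crit}, $N$ has finite index in $\Gamma'$. So $M_1'$ has finite index in $G_1'$, and is open in $G_1$. Since $M_1'\leq\Fix(V)$, the subgroup $\Fix(V)$ is open. Finitely many translates of $V$ cover $X$, so the kernel of the action of $G_1$ on $X$ is open. It is non-trivial because $G_1$ is non-discrete (Lemma \ref{lem-irr}). Being normal, it contains $M_1$.
\end{proof}

\subsection{Proofs of Proposition \ref{prop-dense} and Theorem \ref{thm-main}}

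\begin{proof}[Proof of Proposition \ref{prop-dense}]
Let $\Sigma\subseteq\Gamma\setminus\{1\}$ be a finite set meeting all conjugates of $H$, and let $L=\overline{p_1(H)}$. The subgroups in $\sub(G_1)$ that meet the finite set $p_1(\Sigma)$ form a closed set. It contains all conjugates of $L$ by elements of $p_1(\Gamma)$. By density it contains the closure of the conjugacy class of $L$ in $G_1$. Let $\Y$ be a URS of $G_1$ inside that closure.

The space $\Y$ is the union of the finitely many closed sets $\{L'\in\Y:p_1(\sigma)\in L'\}$, $\sigma\in\Sigma$. One of them has non-empty interior, and the corresponding element $\sigma$ fixes each of its points. So $\Gamma$ does not act topologically freely on $\Y$. By Proposition \ref{prop-free}, $M_1$ normalizes every $L'\in\Y$. Such an $L'$ is non-trivial, because it meets $p_1(\Sigma)$ and $p_1$ is injective on $\Gamma$. So $L'$ contains $M_1$, and in particular is cocompact. By Lemma \ref{lem-cocompact}, $L'$ is a conjugate of $L$. Hence $L$ contains $M_1$.
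\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $H$ be a confined subgroup of $\Gamma$. Every limit $H'$ of conjugates of $H$ is confined too. By Proposition \ref{prop-dense}, $M_i\leq\overline{p_i(H')}$ for all $i$. We have $\Hom(M_i,\R)=0$ by Lemma \ref{lem-simple}. So Theorem \ref{thm-crit} applies, and $H$ has finite index.
\end{proof}

\subsection{URSs and $C^\ast$-simplicity}

\begin{proof}[Proof of Corollary \ref{cor-urs}]
A member of a non-trivial URS is confined, so it has finite index. Its conjugacy class is finite, and equals the URS by minimality. This proves (1). If a minimal action on a compact space is not topologically free, then point stabilizers have finite index by Lemma \ref{lem-stab} and Theorem \ref{thm-main}. Orbits are then finite, and so is the space. This proves (2). Finally, if $H$ has infinite index, then a sequence of conjugates of $H$ converges to the trivial subgroup. Their indicator functions are diagonal matrix coefficients of $\ell^2(\Gamma/H)$, and converge pointwise to the indicator function of the identity. This proves (3).
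\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Csimple}]
The lattice $\Gamma$ is amenable if and only if all the $G_i$ are. In that case its largest amenable URS is $\{\Gamma\}$, and $\Gamma$ is not $C^\ast$-simple. Otherwise no finite index subgroup of $\Gamma$ is amenable, so by Corollary \ref{cor-urs} the only amenable URS is the trivial one. The Furstenberg boundary of $\Gamma$ is then infinite, so the action on it is topologically free. By the theorem of Kalantar--Kennedy \cite{KK}, this is equivalent to $C^\ast$-simplicity.
\end{proof}

\end{document}
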